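\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Equivariant Seiberg--Witten Floer Homotopy\\ of Closed Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Tot}{{\rm Tot}}
\newcommand{\Cone}{{\rm Cone}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\pf}{\noindent\underline{Proof:} }
\newcommand{\eop}{\par\noindent$\diamond$\medskip}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

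\begin{verse}{\em
In der Beschr\"ankung zeigt sich erst der Meister.\\
\vskip .1in
(J. W. Goethe)}
\end{verse}

The Seiberg--Witten Floer homology of a rational homology sphere changes with the metric if it is built from irreducible solutions alone. Marcolli and Wang repaired this by working $U(1)$-equivariantly. Their main result, Theorem 6.1 of \cite{MW}, says that the equivariant groups, with real coefficients, do not depend on the metric and perturbation, except for a shift of grading by the spectral flow of the Dirac operator.

At the level of homology, Kronheimer and Mrowka \cite{KM} have since treated all closed three-manifolds, with integer coefficients. At the level of stable homotopy less is known. For $b_1=0$, Manolescu \cite{Man} constructed an equivariant spectrum with the same invariance property, and its Borel homology is monopole Floer homology \cite{LM}. For $b_1>0$ the index of the Dirac operators over the Picard torus, a class in $K^1$, obstructs his construction \cite{KrMa}. Khandhawit, Lin and Sasahira \cite{KLS} avoid the obstruction by passing to the universal cover of the torus. Sasahira \cite{Sa} and Sasahira--Stoffregen \cite{SS} work over the torus itself, assuming that the obstruction vanishes. In \cite{SS} this means that $c_1$ is torsion and the triple cup product is zero. The same memoir treats families of three-manifolds, again provided that the index of the family is trivialized.

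Furuta and Douglas \cite{Do} proposed that in general the invariant should be a {\em twisted} parametrized spectrum; see also \cite{HM}, \cite{Mae}. The twist is the $K^1$ index, whose lowest component is the spectral flow. An approach to such an object is given in Chapter 6 of Khandhawit's thesis \cite{Kh} (we rely on the account in \cite{KLS}), and work in this direction has been announced by Behrens, Hedenlund and Kragh.

In this paper we construct a twisted Floer spectrum and prove its topological invariance, with no topological hypothesis. The main result is Theorem \ref{main}. It applies to every closed $Spin_c$ three-manifold, whatever its Betti number, Chern class and cup product, and to every smooth family of such manifolds over a compact base, whatever its index. The equivalences between different choices are unique up to homotopies of all orders. When $b_1=0$ the fibre is Manolescu's spectrum (Theorem \ref{compare}).

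The construction uses neither flow lines nor generic perturbations. The Weitzenb\"ock argument of \cite{KM2} shows that the squared $L^2$ norm of the spinor is convex along the flow as soon as it is large. This suggests an explicit index pair, which involves only the Dirac operators coupled to harmonic forms and to finitely many coexact eigenforms. We turn that pair into a definition. Invariance then follows from one estimate on harmonic spinors. Related ideas are the coupled Morse homology of \cite{KM} and the work of Lin and Lipnowski \cite{Lin}, \cite{LL} on manifolds without small coexact eigenvalues. Our deformation argument is modelled on the non-characteristic deformations of \cite{KS}.

For $b_1>0$ the link with the Seiberg--Witten flow that we establish is a deformation of the equations with uniform bounds, Proposition \ref{bounds}. In that case we do not prove that our invariant agrees with those of \cite{KLS} and \cite{SS}, nor that it recovers monopole Floer homology. The last statement is left as a conjecture in those two works for their own invariants.

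The paper is organized as follows. Section 2 contains the estimate on harmonic spinors, Proposition \ref{transv}. In Section 3 we define twisted spectra, give the construction, and reduce it to finite dimensions in Proposition \ref{finite}. Section 4 begins with the statement of Theorem \ref{main}. Its proof rests on Proposition \ref{deform}, and the shift by the spectral flow is derived in Corollary \ref{shift}. Section 5 gives the comparison with the Conley index and a computation for the three-torus.

\subsection{The equations in dimension three}

Let $G=U(1)$, with standard representation $\CC$. Let $Y$ be a closed, connected, oriented Riemannian three-manifold, with a $Spin_c$-structure ${\bf s}$, spinor bundle $S$ and $Spin_c$ connection $A$. Clifford multiplication satisfies $\rho(e^1)\rho(e^2)\rho(e^3)=1$. All forms are imaginary valued. We write $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ for the real pointwise and $L^2$ inner products, and $\|\cdot\|$ for the $L^2$ norm.

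For a 1-form $\alpha$, let $\nabla_\alpha$ and $D_\alpha=D+\rho(\alpha)$ be the covariant derivative and Dirac operator of $A+\alpha$. Put $\ell=*d$. Let $\cH$ be the space of harmonic 1-forms, and let $\delta>0$ be the least absolute value of an eigenvalue of $\ell$ on coexact forms. Define the 1-form $q(\psi)$ by $(\alpha,q(\psi))=(\rho(\alpha)\psi,\psi)$, so that $|q(\psi)|=|\psi|^2$. The Weitzenb\"ock formula is
\begin{equation}\label{weitz}
D_\alpha^2=\nabla_\alpha^*\nabla_\alpha+\cR-\rho(\ell\alpha),
\end{equation}
where the bundle endomorphism $\cR$ does not depend on $\alpha$. For an imaginary function $\xi$ we have $[D_\alpha,\xi]=\rho(d\xi)$, hence
\begin{equation}\label{div}
\langle d\xi,q(\psi)\rangle=2\langle D_\alpha\psi,\xi\psi\rangle.
\end{equation}
After a constant rescaling of $\psi$, the Seiberg--Witten flow is
\begin{equation}\label{SW}
\dot\alpha=-\ell\alpha-q(\psi),\qquad \dot\psi=-D_\alpha\psi.
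\end{equation}
As in \cite{KLS}, it is perturbed by the closed 2-form that cancels the curvature of $\det A$.

A {\em family} $\cY$ is a smooth bundle of such manifolds $Y_t$ over a compact manifold $B$, possibly with corners, together with a $Spin_c$-structure on the vertical tangent bundle and smoothly varying metrics and connections on the fibres.

\section{Harmonic spinors}

\subsection{Low frequency estimate}

Fix a family, and a constant $C>0$ with $\cR\geq -C$ on every fibre. Given $\lambda>0$, let $p$ be the spectral projection of the Hodge Laplacian on 1-forms for the interval $[0,\lambda^2]$.

\begin{lem}\label{low}
There are $\lambda,c>0$ such that, on every fibre and for all smooth $\alpha$ and $\psi$,
\[ \|\nabla_\alpha\psi\|^2\geq (C+1)\|\psi\|^2\qquad\hbox{or}\qquad \|p\,q(\psi)\|\geq c\|\psi\|^2. \]
\end{lem}

\pf Let $\|\psi\|=1$ and $\|\nabla_\alpha\psi\|^2<C+1$. By Kato's inequality $|\psi|$ is bounded in $L^2_1$, hence in $L^6$, independently of $\alpha$. Since $|\nabla q|\leq{\rm const}\,|\psi|\,|\nabla_\alpha\psi|$, the form $q=q(\psi)$ is bounded in $L^{3/2}_1\subset L^2_{1/2}$. Thus $\|(1-p)q\|\leq{\rm const}\,\lambda^{-1/2}$. On the other hand $\|q\|=\|\psi\|_{L^4}^2\geq {\rm vol}(Y)^{-1/2}$. The constants are uniform over $B$, so it suffices to take $\lambda$ large.
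\eop

We fix such $\lambda$ and $c$.

\begin{defin}\label{admissible}
Let $\iota_\pm$ be linear maps from $\RR^{m_\pm}$ to the spans of the eigenforms of $\ell$ with positive, respectively negative, eigenvalues. We call $\iota=\iota_+\oplus\iota_-$ admissible if the following hold.

\noindent (A1) The operators $\Gamma_\pm=\iota_\pm\iota_\pm^*$ commute with $\ell$.

\noindent (A2) For all $\alpha$, and all $\psi$ with $\|\psi\|=1$ and $q(\psi)$ coexact,
\[ \|\nabla_\alpha\psi\|^2+\langle\cR\psi,\psi\rangle+\delta\,|\iota^*q(\psi)|>0. \]
In a family, $\iota$ is required to be smooth and admissible on every fibre.
\end{defin}

\begin{lem}\label{exist}
(i) If (A1) holds and $\iota\iota^*\geq R^2$ on the coexact forms in the image of $p$, where $\delta Rc>C$, then $\iota$ is admissible.

(ii) Every family has an admissible $\iota$.

(iii) If $\iota$ and $\iota'$ are admissible, so is $(\cos\theta)\iota\oplus(\sin\theta)\iota'$.
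\end{lem}

\pf Either alternative of Lemma \ref{low} gives (A2), which proves (i).

For (ii), take $R$ with $\delta Rc>C$ on every fibre, and a smooth compactly supported function $\chi$ equal to $R$ on $[-\lambda,\lambda]$. Cover $B$ by finitely many open sets on each of which, for some $\nu$ beyond the support of $\chi$, the spectral subspaces of $\ell$ for $(0,\nu)$ form a smooth trivial bundle. No eigenvalue crosses zero, since $b_1$ is constant. Choose orthonormal frames $e_{jk}$ of these bundles, and smooth functions $\varphi_j$ subordinate to the cover with $\sum\varphi_j^2=1$. Let $\iota_+$ send the standard basis to the forms $\varphi_j\chi(\ell)e_{jk}$, and define $\iota_-$ in the same way. Then $\iota\iota^*=\chi(\ell)^2$ on coexact forms, and (i) applies.

In (iii), condition (A1) is clear, and the new value of $|\iota^*q|$ is at least the smaller of the two old ones.
\eop

\subsection{Transversality}

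For $z=(a,b_+,b_-)\in\cH\times\RR^{m_+}\times\RR^{m_-}$ put
\[ D_z=D+\rho(a+\iota_+b_++\iota_-b_-). \]
If $\psi\in\ker D_z$ has norm one, let $(\zeta_a,\zeta_+,\zeta_-)$ be the gradient at $z$ of the function $z'\mapsto\langle D_{z'}\psi,\psi\rangle$. We say that the operators $D_z$ are {\em transverse} if there is no such pair $(z,\psi)$ with $|b_\pm|\leq1$ for which
\begin{equation}\label{char}
\zeta_a=0,\qquad \zeta_+=-\kappa_+b_+,\qquad \zeta_-=\kappa_-b_-
\end{equation}
for some numbers $\kappa_\pm\geq0$ satisfying $\kappa_\pm(1-|b_\pm|)=0$.

\begin{prop}\label{transv}
If $\iota$ is admissible, the operators $D_z$ are transverse.
\end{prop}

\pf Suppose that (\ref{char}) holds, and put $q=q(\psi)$. Then $\zeta_\pm=\iota_\pm^*q$, and $\zeta_a$ is the harmonic part of $q$. By (\ref{div}) the form $q$ is coclosed, so it is coexact. We claim that
\begin{equation}\label{sign}
\langle\ell\iota_\pm b_\pm,q\rangle\leq-\delta\,|\iota_\pm^*q|.
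\end{equation}
If $\kappa_\pm=0$, then $q$ is orthogonal to the image of $\iota_\pm$. This image is $\ell$-invariant by (A1), so both sides vanish. If $\kappa_\pm>0$, then $\kappa_\pm=|\iota_\pm^*q|$ and $\iota_\pm b_\pm=\mp\Gamma_\pm q/\kappa_\pm$. Now (\ref{sign}) follows from $\pm\langle\ell\Gamma_\pm q,q\rangle\geq\delta|\iota_\pm^*q|^2$.

With $\alpha=a+\iota_+b_++\iota_-b_-$, formula (\ref{weitz}) gives
\[ 0=\|\nabla_\alpha\psi\|^2+\langle\cR\psi,\psi\rangle-\langle\ell\alpha,q\rangle\geq\|\nabla_\alpha\psi\|^2+\langle\cR\psi,\psi\rangle+\delta\,|\iota^*q|. \]
This contradicts (A2).
\eop

\section{The equivariant Floer spectrum}

\subsection{Twisted spectra}

A {\em pair} $(\Omega,\Omega')$ is a $G$-space with an open invariant subset, and $\Cone(\Omega,\Omega')$ is the mapping cone of the inclusion. The cone of a product of pairs is weakly equivalent to the smash product of the cones. For a representation $V$ we write $[V]=(V,V\setminus0)$, whose cone is equivalent to $S^V$. Spectra are genuine $G$-spectra, and all equivalences are equivariant.

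Given a family, let $H_t=L^2(Y_t,S)$, and let $\Pi_t$ be the non-negative spectral projection of the Dirac operator. Let $\Gr_t$ be the space of closed complex subspaces $P\subset H_t$ whose orthogonal projection $\pr_P$ differs from $\Pi_t$ by a compact operator. These spaces form a bundle $\Gr\to B$ with fibre homotopy equivalent to $\ZZ\times BU$. It has a section exactly when the index of the family vanishes in $K^1(B)$; see \cite{MP}, \cite{Pr}.

We use the following standard fact. If $f$ is a smooth function, constant near $\pm\infty$, then $f$ takes a smooth family of self-adjoint first order elliptic pseudodifferential operators to a family which is smooth in the operator norm. Modulo compact operators, the result depends only on the principal symbol and on $f(\pm\infty)$. Compact perturbations of $\Pi_t$ are given the norm topology in smooth local trivializations. This is independent of the trivialization, since strongly continuous families of unitaries act continuously on compact operators.

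\begin{defin}\label{twisted}
A twisted spectrum over $B$ consists of an integer $m$, of pairs $\Omega_n=(\Omega_n,\Omega_n')$, $n\geq0$, with invariant maps to $\Gr$, and of continuous families of equivariant maps between their fibres,
\begin{equation}\label{structure}
\Omega_n(P)\times[\CC]\to\Omega_{n+1}(P),\qquad \Omega_n(P)\times[P'\ominus P]\to\Omega_n(P')\quad(P\subset P').
\end{equation}
The second maps are unital and associative, and commute with the first. For a space $T$ mapping to $\Gr$ put
\[ X(T)=\mathop{\rm hocolim}_n\ \Sigma^{-m}\Sigma^{-n\CC}\,\Sigma^\infty\Cone(\Omega_n|_T,\Omega_n'|_T). \]
Two conditions are required.

\noindent (T1) The maps $S^{P'\ominus P}\wedge X(P)\to X(P')$ are equivalences.

\noindent (T2) If $t\mapsto P_t$ is a continuous lift to $\Gr$ of a smooth simplex $\Delta\to B$, then $X(P_t)\to X(\Delta)$ is an equivalence for every $t\in\Delta$.
\end{defin}

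The lifted simplices form a simplicial set weakly equivalent to $\Gr$. By (T2), $X$ is a functor on its category of simplices which sends every morphism to an equivalence, that is, a local system of $G$-spectra on $\Gr$. By (T1), adding a vector space to $P$ suspends the local system by that vector space. This is a point-set form of the notion of Furuta and Douglas \cite{Do} for a polarized Hilbert bundle. If $\Gr$ has a section, pulling back gives an ordinary parametrized spectrum over $B$.

{\em Equivalence} of twisted spectra is generated by three relations. The first is the existence of a map which respects (\ref{structure}) and induces equivalences on all $X(P)$. The second replaces $(\Omega_n,m)$ by $(\Omega_n\times[\RR],m+1)$. The third relates the two ends of a twisted spectrum over $B\times[0,1]$.

\subsection{The construction}

Let $\iota$ be admissible for $\cY$. Put
\[ Z_t=\{(a,b_+,b_-)\in\cH_t\times\RR^{m_+}\times\RR^{m_-}:\ |b_+|<1\}, \]
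and let $E_z\subset H_t$ be the non-negative spectral subspace of $D_z$. One should think of the set of $(z,\psi)$ with $|b_-|\leq1$ and $\psi\in E_z$ as the stable set of a flow. The following definition collapses its complement.

\begin{defin}\label{SWF}
For $P\in\Gr_t$, let $\Omega_n(P)$ be the space of triples $(z,\Phi,y)$, where $z\in Z_t$, $y\in P\oplus\CC^n$, and $\Phi:H_t\to P\oplus\CC^n$ is a compact perturbation of $\pr_P$ which is injective on $E_z$. Put
\[ \Omega_n'(P)=\{(z,\Phi,y):\ |b_-|>1\ \hbox{ or }\ y\notin\Phi(E_z)\}. \]
The group $G$ acts on $y$ by multiplication, both maps (\ref{structure}) send $((z,\Phi,y),u)$ to $(z,\Phi,y+u)$, and $m=m_-$. We denote these data by $SWF(\cY,\iota)$.
\end{defin}

The subspaces $E_z$ jump, so we need a remark on continuity. Let $I_n$ be the space of the $(P,z,\Phi)$ which occur in Definition \ref{SWF}.

\begin{lem}\label{inverse}
Injectivity of $\Phi$ on $E_z$ is an open condition. There is a norm continuous family of operators $\Lambda:P\oplus\CC^n\to H_t$, parametrized by $I_n$, with $\Lambda\Phi=1$ on $E_z$. The subset $\Omega_n'$ is open.
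\end{lem}

\pf Given $z_0$, choose $\epsilon>0$ so that $D_{z_0}$ has no eigenvalue in $[-\epsilon,0)$. For nearby $z$, in the same or in nearby fibres, the spectral subspaces $F_z$ for $(-\epsilon,\infty)$ vary continuously and contain $E_z$, and $F_{z_0}=E_{z_0}$. The restriction of $\Phi$ to $F_z$ is Fredholm. If it is injective at one point, it is therefore bounded below nearby and has a continuous left inverse there. A partition of unity gives $\Lambda$.

Finally, $y\in\Phi(E_z)$ if and only if $\Phi\Lambda y=y$ and $f(D_z)\Lambda y=0$, where $f$ is smooth, constant near $-\infty$, and vanishes exactly on $[0,\infty)$. This is a closed condition.
\eop

\subsection{Finite dimensional reduction}

We now work over a simplex $\Delta$, possibly a point, with a lift $P_t$ to $\Gr$. We trivialize the family, identify the spaces $H_t$ unitarily with one space $H$, and identify $\cH_t$ with $H^1(Y,i\RR)$. From now on $z=(t,a,b_+,b_-)$ includes the parameter. For a subset $U$ of $Z=\bigcup_tZ_t$, we write $X(U)$ for the spectrum formed from the triples with $z\in U$.

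Here and in Section 4.1, $D_z$ may be any smooth family of self-adjoint first order elliptic pseudodifferential operators whose principal symbol depends only on $t$.

\begin{lem}\label{fixPhi}
Let $z\mapsto(P_t,z,\Phi_*(z))\in I_k$ be continuous on $U$. Then the triples with $\Phi=\Phi_*(z)$, at the levels $n\geq k$, define a spectrum whose inclusion in $X(U)$ is an equivalence.
\end{lem}

\pf Any element of an equivariant stable homotopy group of the cofibre is carried by the part of $\Omega_n$ over a compact set $\Xi\subset I_n$, for some $n$. It therefore suffices to find $j$ such that the inclusion of pairs $\Omega_{n+j}|_\Xi\to\Omega_{n+j}$ can be deformed into $\{\Phi=\Phi_*\}$, keeping that subset and the coordinate $z$ fixed.

The operators $(1-\tau)\Phi+\tau\Phi_*$ have finite dimensional kernels on $E_z$. By compactness and Lemma \ref{inverse}, there is one operator $e:H\to\CC^j$ which is injective on all these kernels, for all points of $\Xi$ and all $\tau\in[0,1]$. Then
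\[ \Phi_\tau=\bigl((1-\tau)\Phi+\tau\Phi_*,\ \tau(1-\tau)\|\Phi-\Phi_*\|\,e\bigr) \]
is a path in $I_{n+j}$ from $\Phi$ to $\Phi_*$, constant when $\Phi=\Phi_*$. Let $\Lambda_\tau$ be the left inverses of Lemma \ref{inverse} along this path, and solve
\[ g_\tau'=\Phi_\tau'\Lambda_\tau g_\tau,\qquad g_0=1. \]
The $g_\tau$ are invertible and complex linear. For $\psi\in E_z$, the vectors $g_\tau\Phi\psi$ and $\Phi_\tau\psi$ solve the same initial value problem, so $g_\tau\Phi(E_z)=\Phi_\tau(E_z)$. Thus $(z,\Phi_\tau,g_\tau y)$ is the required deformation.
\eop

Let $K$ be a compact convex set of parameters $z$. A {\em reduction} over $K$ is a smooth orthogonal splitting $H=F_z^-\oplus V_z\oplus F_z^+$, with $V_z$ finite dimensional, together with smooth Hermitian operators $M_z$ on $V_z$, such that:

\medskip
\noindent (R1) $E_z=F_z^+\oplus V_z^{\geq0}$, where $V_z^{\geq0}$ is the non-negative spectral subspace of $M_z$;

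\noindent (R2) $\ker M_z=\ker D_z$, and the $z$-derivatives of $M_z$ and $D_z$ define the same Hermitian forms on this kernel.

\medskip
\noindent We trivialize $V_z=V$ by a smooth unitary frame and put $Q(z,\psi)=\langle M_z\psi,\psi\rangle$. For $U\subset K\cap Z$ let
\[ U'=U\cap\{|b_-|>1\},\qquad \cN(U)=\{(z,\psi)\in U\times S(V):\ |b_-|>1\hbox{ or }Q<0\}, \]
where $S(V)$ is the unit sphere. Let $\Tot(U)$ be the total homotopy cofibre of the square
\begin{equation}\label{square}
\begin{array}{ccc} U'\times S(V)&\to&\cN(U)\\ \downarrow&&\downarrow\\ U'&\to&U.\end{array}
\end{equation}

\begin{prop}\label{finite}
Reductions exist over every $K$. For any reduction there is an equivalence
\[ X(U)\simeq\Sigma^{-m_-}\Sigma^{-d\CC}\,\Sigma^\infty\Tot(U), \]
natural for inclusions of subsets $U\subset K\cap Z$. Here $d$ is the index of $\pr_{P_t}:F_z^+\oplus V_z\to P_t$.
\end{prop}

\pf The first part is the usual construction of spectral sections \cite{MP}. Let $f$ be smooth and non-decreasing, with $f(x)=x$ near $0$ and $f(x)=\pm1$ for $\pm x\geq1$. Put $J_z=f(D_z)$. Solving $u'=\frac14[J',J]u$ along the rays from a point $z_0\in K$, with $u_{z_0}=1$, we obtain a smooth family of unitaries $u_z$. Since $J_z^2=1$ modulo compact operators, $u_z^*J_zu_z$ is constant modulo compact operators.

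Let $H^+=E_{z_0}$, and let $H^-$ be its orthogonal complement. Choose smooth functions $f_\pm$, equal to $0$ for $\pm x\leq1$ and to $1$ for $\pm x\geq2$. The restrictions of $(f_\pm(D_z)-1)u_z$ to $H^\pm$ form a compact family of compact operators. So they all have norm at most $1/2$ on some closed subspace $H_1^\pm\subset H^\pm$ of finite codimension. Put $F_z^\pm=f_\pm(D_z)u_zH_1^\pm$. These are smooth families of closed subspaces, $J_z=\pm1$ on them, and their sum has finite codimension. Let $V_z$ be its orthogonal complement and $M_z=J_z|_{V_z}$. Then (R1) holds. To obtain (R2), write $f(x)=xk(x)$ and differentiate $\langle D_{z'}\psi,k(D_{z'})\psi\rangle$ at $z'=z$, for $\psi\in\ker D_z$.

Now take any reduction. By compactness there is $e:H\to\CC^k$ such that $\Phi_*=(\pr_{P_t},e)$ is injective on $F_z^+\oplus V_z$ for all $z\in K$. The cokernels form a trivial bundle of rank $k-d$, and $\Phi_*$ identifies $P_t\oplus\CC^k$ with $F_z^+\oplus V\oplus\CC^{k-d}$. Apply Lemma \ref{fixPhi} and contract the summand $F_z^+$. We find that $X(U)$ is the stated desuspension of the cone of
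\[ \bigl(U\times V,\ \{z\in U'\hbox{ or }\psi\notin V_z^{\geq0}\}\bigr). \]
The second set contains the open set $\{z\in U'\hbox{ or }Q<0\}$. The semiflow $\psi\mapsto e^{-\tau M_z}\psi$ preserves both, and it eventually carries each point of the larger set, hence each compact subset, into the smaller. So the inclusion is a weak equivalence. The smaller set is the union of the open sets $U'\times V$ and $\cN(U)\times(0,\infty)$, which meet in $U'\times S(V)\times(0,\infty)$. This gives (\ref{square}).
\eop

\section{Topological invariance}

We can now state our main result.

\begin{thm}\label{main}
Let $\cY$ be any family of closed, connected, oriented $Spin_c$ three-manifolds over a compact manifold $B$.

(a) For every admissible $\iota$, the data $SWF(\cY,\iota)$ form a twisted spectrum over $B$. The construction commutes with isomorphisms of families and with pullback along smooth maps $B'\to B$.

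(b) Up to equivalence, this twisted spectrum is independent of the metrics, of the connections and of $\iota$.

(c) Adding zero summands to $\iota$ changes it by a natural equivalence. After adding such summands, every smooth family of choices parametrized by the sphere $S^{k-1}$ extends to the $k$-ball. Thus the equivalences in (b) are unique up to homotopies of all orders.
\end{thm}

The main point is condition (T2). The space $\cH$ is not compact and there is no reduction over all of it, so we need a deformation whose speed along $\cH$ is bounded independently of the reduction.

\subsection{Deformation of the parameter}

We keep the notation of Section 3.3. Let ${\cal S}$ be the set of pairs $(z,\zeta)$, where $|b_\pm|\leq1$ and $\zeta=(\zeta_t,\zeta_a,\zeta_+,\zeta_-)$ is the gradient of $\langle D_z\psi,\psi\rangle$ for some unit $\psi\in\ker D_z$. We make the following assumption.

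\medskip
\noindent (H) The operators are transverse for each $t$, and ${\cal S}$ is invariant under a cocompact lattice of translations in $a$.

\begin{lem}\label{field}
Assume (H). There is a constant $\gamma$ with the following property. For every $r$ and every reduction over
\[ K=\Delta\times\{|a|\leq r\}\times\{|b_+|\leq1\}\times\{|b_-|\leq2\}, \]
there is a smooth invariant vector field $v=(w_a,w_+,w_-,\eta)$ on $K\times S(V)$, with no $t$-component, such that:

\noindent (1) $|w_a|\leq\gamma$, and $w_-=0$ near $|b_-|=2$;

\noindent (2) $w_+\cdot b_+<0$ where $|b_+|=1$, and $w_-\cdot b_->0$ where $|b_-|=1$;

\noindent (3) $dQ(v)+|\partial_tQ|<0$ where $Q=0$ and $|b_-|\leq1$.
\end{lem}

\pf Finitely many linear functionals are simultaneously negative on some vector unless a non-trivial combination with non-negative coefficients vanishes (Gordan's theorem). So transversality says that for each $(z,\zeta)\in{\cal S}$ there is $w=(w_a,w_+,w_-)$ which satisfies (2) and $\zeta\cdot w<0$. After rescaling, $\zeta\cdot w+|\zeta_t|<0$. The same $w$ serves at nearby points of ${\cal S}$. By elliptic regularity ${\cal S}$ is compact modulo the lattice, so finitely many vectors $w$ suffice. Let $\gamma$ bound their lengths.

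We now choose $v$ near each point $(z,\psi)$ of $K\times S(V)$. If $|b_-|>1$, take $v=(0,-b_+,0,0)$. If $|b_-|\leq1$ and $M_z\psi=0$, take one of the vectors $w$ above and $\eta=0$; then (3) follows from (R2). At the remaining points take $w=(0,-b_+,b_-)$. If $Q\neq0$ there, take $\eta=0$. If $Q=0$, then $M_z\psi$ is a non-zero tangent vector to the sphere, and (3) holds when $\eta$ is a large negative multiple of it.

Each choice extends to a small neighbourhood, which we take inside $\{|b_-|<3/2\}$ whenever $|b_-|\leq1$. The conditions are convex in $v$. We patch with a partition of unity and average over $G$.
\eop

\begin{prop}\label{deform}
Assume (H). Then $X(Z_{t_0})\to X(Z)$ is an equivalence for every $t_0\in\Delta$.
\end{prop}

\pf Fix $r$, a reduction over $K$, and $v$ as in Lemma \ref{field}. Put
\[ U_r=\{z\in K:\ |a|+\gamma|t-t_0|<r,\ |b_+|<1\},\qquad U_r^0=U_r\cap\{t=t_0\}. \]

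\noindent{\bf Claim:} The inclusion $U_r^0\subset U_r$ induces an equivalence on each corner of (\ref{square}).

For the three corners other than $\cN$, move $t$ linearly to $t_0$. Given a point of $\cN(U_r)$ with parameter $t_1$, solve
\[ \dot t=t_0-t_1,\qquad(\dot a,\dot b_+,\dot b_-,\dot\psi)=|t_1-t_0|\,v \]
for unit time. By (1) the quantity $|a|+\gamma|t-t_0|$ does not increase, and the condition $|b_-|\leq2$ is preserved. By (2) the conditions $|b_+|<1$ and $|b_-|>1$ are preserved. At a first exit from $\cN(U_r)$ we would therefore have $|b_-|\leq1$, $Q=0$ and $\dot Q\geq0$, which contradicts (3). The solution is constant if $t_1=t_0$. So we have a deformation retraction of $\cN(U_r)$ onto $\cN(U_r^0)$, and the Claim follows.

By Proposition \ref{finite}, $X(U_r^0)\to X(U_r)$ is an equivalence. As $r\to\infty$ the $U_r$ form an increasing open cover of $Z\cap\{|b_-|\leq2\}$, so we may pass to the homotopy colimit. By excision, the restriction $|b_-|\leq2$ changes neither spectrum.
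\eop

\subsection{Proof of topological invariance}

\noindent\underline{Proof of Theorem \ref{main}:} (a) Compatibility with isomorphisms and pullback is immediate from Definition \ref{SWF}, and so are the identities required of the maps (\ref{structure}).

For (T1), let $U\subset Z_t$ be bounded and open. Choose $\Phi_*=(\pr_P,e)$ injective on $E_z$ for all $z\in U$. The same $\Phi_*$ serves for $P'\supset P$, and at $\Phi=\Phi_*$ the second map of (\ref{structure}) is a homeomorphism of pairs. Apply Lemma \ref{fixPhi}, and let $U$ exhaust $Z_t$.

For (T2), it suffices by Proposition \ref{deform} to check (H). Transversality is Proposition \ref{transv}. Translation of $a$ by an element of $H^1(Y,2\pi i\ZZ)$ conjugates $D_z$ by harmonic gauge transformations which depend smoothly on $t$. Apart from the conjugation, the derivative of $D_z$ changes only by a commutator with $D_z$. This contributes nothing to $\zeta$, so ${\cal S}$ is invariant.

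(c) Add a coordinate $x$ on which $\iota$ vanishes. If $x$ belongs to $b_+$, the new pairs deformation retract to the old ones by contracting $x$. If $x$ belongs to $b_-$, the new space is $\Omega_n\times\RR$, with the subset
\[ \{|b_-|^2+x^2>1\ \hbox{ or }\ y\notin\Phi(E_z)\}. \]
The identity maps this pair to $\Omega_n\times[\RR]$. Dilation of $x$ preserves both subsets and pushes each compact part of the larger into the smaller. So this map is a weak equivalence, over any $T$. Since $m_-$ has increased by one, we have an equivalence of twisted spectra.

Given choices parametrized by $S^{k-1}$, extend them radially over a collar in the ball. Extend the metrics and then the connections over the whole ball by convexity. Let $\iota'$ be admissible for the resulting family, and let $\theta$ be a smooth function on the ball, equal to $0$ near the boundary and to $\pi/2$ outside a smaller collar. By Lemma \ref{exist}, $(\cos\theta)\iota\oplus(\sin\theta)\iota'$ is an admissible extension of $\iota\oplus0$.

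Statement (b) is the case $k=1$ of (c), combined with (a) over $B\times[0,1]$.
\eop

\subsection{The Picard torus and the index shift}

For a single manifold, consider the connections $A+a$, with $a\in\cH$, modulo the harmonic gauge transformations equal to $1$ at a base point. They form a family over the Picard torus $H^1(Y,i\RR)/H^1(Y,2\pi i\ZZ)$. Denote its twisted spectrum by $SWF(Y,{\bf s})$. Let $P^+$ be the positive spectral subspace of $D$, and write $X(Y,{\bf s},g,A)=X(P^+)$ for the corresponding fibre.

\begin{corol}\label{shift}
For every closed, connected, oriented $Spin_c$ three-manifold, $SWF(Y,{\bf s})$ is a topological invariant up to equivalence. If $SF$ is the complex spectral flow of the Dirac operator from $(g_0,A_0)$ to $(g_1,A_1)$, then
\[ X(Y,{\bf s},g_1,A_1)\simeq\Sigma^{SF\cdot\CC}X(Y,{\bf s},g_0,A_0). \]
In particular, their Borel homology groups, with any coefficients, agree up to a shift by $2SF$.
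\end{corol}

\pf A path of metrics, connections and base points gives a family over the product of the torus with $[0,1]$, and Theorem \ref{main} applies. For the formula, lift the path of $(g,A)$ to a path $P_t$ in $\Gr$ starting at $P_0^+$. By (T2), $X(P_1)\simeq X(P_0^+)$. The dimension of $P_1^+$ relative to $P_1$ is $SF$, and relative dimension classifies the components of $\Gr_1$. So we may arrange that one of $P_1$ and $P_1^+$ contains the other, and use (T1).
\eop

\section{Comparison with the Conley index}

Let $\pi$ be the orthogonal projection onto coclosed 1-forms. For $s\in[0,1]$ put $\Theta_s=s+(1-s)p$, and consider on $\ker d^*\oplus\Gamma(S)$ the equations
\begin{equation}\label{flow}
\dot\alpha=-\ell\alpha-\pi\Theta_sq(\psi),\qquad\dot\psi=-D_\alpha\psi-\xi\psi,
\end{equation}
where $d\xi=(1-\pi)\Theta_sq(\psi)$ and $\int_Y\xi=0$. For $s=1$ this is (\ref{SW}) in Coulomb gauge. We abbreviate (\ref{flow}) to $\dot x=-Lx-\nu_s(x)$, with $L=(\ell,D)$.

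Suppose that $b_1(Y)=0$ and $\det A$ is flat. Let $\cV^\mu$ be the spectral subspace of $L$ for $[-\mu,\mu]$, with projection $\pi_\mu$ and non-positive part $\cV^\mu_{\leq0}$. Manolescu \cite{Man} proves the following. For $R'$ large, and then $\mu$ large, the closed $L^2_5$ ball of radius $R'$ in $\cV^\mu$ is an isolating neighbourhood for $\dot x=-Lx-\pi_\mu\nu_1(x)$. If $I^\mu$ is its equivariant Conley index \cite{Co}, then $\Sigma^{-\cV^\mu_{\leq0}}\Sigma^\infty I^\mu$ is independent of $R'$ and $\mu$. His invariant is this spectrum, formally desuspended by a rational multiple $n(Y,{\bf s},g)$ of $\CC$.

\begin{thm}\label{compare}
If $b_1(Y)=0$ and $\det A$ is flat, then
\[ X(Y,{\bf s},g,A)\simeq\Sigma^{-\cV^\mu_{\leq0}}\Sigma^\infty I^\mu. \]
\end{thm}

\subsection{Bounds on flow lines}

In this subsection $Y$ and $A$ are arbitrary. We write $\tau$ for time and $\|\cdot\|_r$ for the $L^2_r$ norm defined by $L$. For $|\tau|\leq2$, the Green's function of $\partial_\tau+L$ maps $L^2_r$ to $L^2_{r+7/8}$ with norm $O(|\tau|^{-7/8})$. Applying it to a cutoff multiple of $x$, we get
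\begin{equation}\label{linear}
\sup_{J'}\|x\|_{r+7/8}\leq{\rm const}\,\sup_J\bigl(\|\dot x+Lx\|_r+\|x\|_r\bigr)
\end{equation}
for every real $r$, when $J'$ is a compact interval in the interior of $J$. On coexact forms the Green's function decays exponentially. So the last term may be omitted if $x$ is coexact and bounded, and $J=J'=\RR$.

We call a solution of (\ref{flow}) on $\RR$ {\em bounded} if it stays in a bounded subset of $L^2_5$ modulo harmonic gauge transformations. By (\ref{linear}) it is then smooth. Put $h_0=(C+1)/c^2$. Lemma \ref{low} gives
\begin{equation}\label{convex}
\|\nabla_\alpha\psi\|^2+\langle\cR\psi,\psi\rangle+\|p\,q(\psi)\|^2\geq\|\psi\|^2\qquad\hbox{if }\|\psi\|^2\geq h_0.
\end{equation}

\begin{prop}\label{bounds}
Every bounded solution of (\ref{flow}) satisfies $\|\psi\|^2<h_0$. Modulo harmonic gauge transformations, it is bounded in each $L^2_j$ by a constant independent of the solution and of $s$.
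\end{prop}

\pf In temporal gauge the equations are $\dot\alpha=-\ell\alpha-\Theta_sq$ and $\dot\psi=-D_\alpha\psi$. By (\ref{weitz}), $\ddot\psi=\nabla_\alpha^*\nabla_\alpha\psi+\cR\psi+\rho(\Theta_sq)\psi$. Therefore
\begin{equation}\label{pointwise}
{\textstyle\frac12}(\partial_\tau^2-d^*d)|\psi|^2=|\dot\psi|^2+|\nabla_\alpha\psi|^2+(\cR\psi,\psi)+(\Theta_sq,q).
\end{equation}
Integrate over $Y$, and use $\Theta_s\geq p$ and (\ref{convex}). The function $h=\|\psi\|^2$ satisfies $\ddot h\geq2h$ wherever $h\geq h_0$. If it reached $h_0$, it would be unbounded in one direction of time. So $h<h_0$.

It follows that $p\,q$ is uniformly bounded in $C^0$. The right side of (\ref{pointwise}) is then at least $(s|\psi|^2-C')|\psi|^2$, with $C'$ uniform. Consider the maxima of $|\psi|^2-\epsilon\sqrt{1+\tau^2}$ and let $\epsilon\to0$. We obtain $s|\psi|^2\leq C'$. Hence $\Theta_sq$ is uniformly bounded in $C^0$.

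This bounds $\xi$ in $L^2_1$, the coexact part of $\alpha$ in $L^2_{7/8}$, and the speed of the harmonic part. On any time interval of length two, $\alpha$ is thus bounded in $L^2_{3/4}$ after a harmonic gauge transformation. We now use (\ref{linear}) on shrinking intervals. The multiplication $L^2_{3/4}\times L^2_r\to L^2_{r-3/4}$, for $0\leq r<3/4$, improves the bound on $\psi$ by $1/8$ of a derivative at each step, from $L^2$ to $L^2_{3/4}$. For $3/4\leq r<3/2$, a bound on $x$ in $L^2_r$ bounds $\nu_s(x)$ in $L^2_{2r-3/2}$, hence $x$ in $L^2_{2r-5/8}$. Three steps reach $r=13/8$. From there on $L^2_r$ is an algebra, and each step gains $7/8$.
\eop

\subsection{The isolating block}

\noindent\underline{Proof of Theorem \ref{compare}:} Since $b_1=0$, the form $\alpha$ is coexact, and we denote it by $b$. Let $W=W_+\oplus W_-$ be the space of coexact forms in the image of $p$, split by the sign of $\ell$. Let $V$ be the spinor part of $\cV^\mu$. Fix $R$ with
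\begin{equation}\label{R}
\delta Rc>C,\qquad\delta R>\sup\{\|p\,q(\psi)\|:\ \|\psi\|^2\leq h_0\}.
\end{equation}
We take $R'$ large after $R$, and $\mu$ large after $R'$.

\medskip
\noindent{\bf Claim 1:} $\Sigma^{-\cV^\mu_{\leq0}}\Sigma^\infty I^\mu\simeq\Sigma^{-(W_-\oplus V_{\leq0})}\Sigma^\infty I'$, where $I'$ is the Conley index of the $R'$-ball in $W\oplus V$ for the flow
\begin{equation}\label{reduced}
\dot b=-\ell b-\pi p\,q(\psi),\qquad\dot\psi=-\pi_\mu(D_b\psi+\xi\psi),\qquad d\xi=(1-\pi)p\,q(\psi).
\end{equation}

\noindent\underline{Proof of Claim 1:} By (\ref{linear}), complete trajectories of $\dot x=-Lx-\pi_\mu\nu_s(x)$ in the ball are bounded in every Sobolev norm, uniformly in $\mu$ and $s$. As $\mu\to\infty$, any sequence of them has a subsequence converging locally to a bounded solution of (\ref{flow}). By Proposition \ref{bounds}, the ball is isolating for all $s$ when $\mu$ is large. By continuation we may set $s=0$.

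Then $(1-p)b$ solves a linear hyperbolic equation, so it vanishes on the invariant set. That set is therefore unchanged if $\rho(b)\psi$ is replaced by $\rho(pb+\sigma(1-p)b)\psi$, for $\sigma\in[0,1]$. At $\sigma=0$ the flow is the product of (\ref{reduced}) with a linear flow, whose Conley index is the sphere of its negative space.

\medskip
\noindent{\bf Claim 2:} Put $Q=\langle D_b\psi,\psi\rangle$. Then $I'\simeq N/N^-$, where
\[ N=\{(b,\psi)\in W\oplus V:\ \|b_+\|\leq R,\ \|b_-\|\leq R,\ \|\psi\|^2\leq h_0\}, \]
\[ N^-=N\cap\bigl(\{\|b_-\|=R\}\cup\{\|\psi\|^2=h_0,\ Q\leq0\}\bigr). \]

\noindent\underline{Proof of Claim 2:} By (\ref{R}), the flow points strictly inward along $\|b_+\|=R$ and strictly outward along $\|b_-\|=R$. The derivative of $\|\psi\|^2$ is $-2Q$. If $\pi_\mu$ is omitted from (\ref{reduced}), then (\ref{div}) and (\ref{weitz}) give
\begin{align*}
-\dot Q&=2\|D_b\psi\|^2+\langle\ell b,q\rangle+\|p\,q\|^2\\
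&=\|D_b\psi\|^2+\|\nabla_b\psi\|^2+\langle\cR\psi,\psi\rangle+\|p\,q\|^2.
\end{align*}
By (\ref{convex}) this is at least $\|D_b\psi\|^2+h_0$ when $\|\psi\|^2=h_0$. Restoring $\pi_\mu$ changes $\dot Q$ by
\[ 2\langle(1-\pi_\mu)\rho(b)\psi,(\rho(b)+\xi)\psi\rangle. \]
On $N$, both $b$ and $\xi$ are bounded in every $C^j$ independently of $\mu$. So this error is at most ${\rm const}\,\mu^{-1}(1+\|D_b\psi\|)$. For large $\mu$ we get $\dot Q<0$ on the face $\|\psi\|^2=h_0$. Every boundary point of $N$ thus leaves $N$ immediately in forward or backward time. That is, $N$ is an isolating block, with exit set $N^-$. The exit time is continuous, so $N^-\subset N$ is a cofibration.

It remains to see that $N$ and the ball isolate the same set. By (\ref{linear}), complete trajectories in $N$ are bounded in $L^2_5$ independently of $\mu$, so they lie in the ball if $R'$ is large. Conversely, bounded solutions of (\ref{flow}) with $s=0$ satisfy $\|\psi\|^2<h_0$, and hence $\|b_\pm\|<R$ by (\ref{R}). By the convergence used in Claim 1, complete trajectories in the ball lie in $N$ for large $\mu$.

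\medskip
\noindent{\bf Claim 3:} $X(Y,{\bf s},g,A)\simeq\Sigma^{-(W_-\oplus V_{\leq0})}\Sigma^\infty(N/N^-)$.

\noindent\underline{Proof of Claim 3:} Let $\iota_\pm$ be $R$ times isometries onto $W_\pm$. This is admissible by Lemma \ref{exist}. From now on we use the coordinates given by $\iota$, in which the faces of $N$ are $|b_\pm|=1$. For $t\in\Delta=[0,1]$ consider
\[ D_{(t,b)}=D+(1-t)\rho(\iota b)+t\,\pi_\mu\rho(\iota b)\pi_\mu. \]
These operators are transverse for all $t$ when $\mu$ is large. Otherwise there are unit spinors in their kernels satisfying (\ref{char}), with $\mu\to\infty$. They are bounded in $L^2_1$, so a subsequence converges in $L^2$, together with $t$, $b$, $\zeta_\pm$ and $\kappa_\pm=|\zeta_\pm|$. The limit contradicts Proposition \ref{transv}. There is no variable $a$, so (H) holds. By Proposition \ref{deform} we may compute $X(P^+)$ at $t=1$.

At $t=1$ the constant space $V$, with $M_b=\pi_\mu D_{\iota b}|_V$, is a reduction, and $d=\dim_\CC V_{\leq0}$. By Proposition \ref{finite} and excision,
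\[ X(P^+)\simeq\Sigma^{-(W_-\oplus V_{\leq0})}\Sigma^\infty\Tot(U),\qquad U=\{|b_+|<1,\ |b_-|\leq2\}. \]
Replace every strict inequality in (\ref{square}) by a weak one, and call the resulting sets $\bar U$, $\bar U'$ and $\bar\cN$. No corner changes its homotopy type. For $\cN$ this follows from Lemma \ref{field}: the forward flow of $v$ preserves $\cN(U)$ and $\bar\cN$, and carries $\bar\cN$ into $\cN(U)$ in any positive time. If $D(V)$ is the unit ball, the total cofibre of the new square is
\[ \bar U\times D(V)\big/\bigl(\bar U'\times D(V)\cup\bar\cN\bigr)\cong N/N^-. \]
Here the quotient is a homotopy cofibre, because the inclusion is a pushout of $N^-\subset N$. The three Claims prove the Theorem.
\eop

\begin{rem}
For $b_1>0$, Proposition \ref{bounds} and the computation of $\dot Q$ before projection still hold. Thus the Seiberg--Witten flow is joined, with uniform compactness, to a flow for which $\cH\times\{\|b_\pm\|\leq R\}\times\{\|\psi\|^2\leq h_0\}$ is formally an isolating block. This is the origin of Definition \ref{SWF}. We expect, but have not proved, that $X(Y,{\bf s},g,A)$ is the homotopy colimit of the unfolded system of type A in \cite{KLS}.
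\end{rem}

\subsection{The three-torus}

Let $Y=T^3$ be flat, with $A$ the trivial connection. The triple cup product is non-zero, so \cite{SS} does not apply; this example is also studied in \cite{Kh}. Here $\cR=0$. If $\psi\neq0$ and $\nabla_\alpha\psi=0$, then $q(\psi)$ is parallel and non-zero, hence not coexact. So we may take $m_\pm=0$, and $Z=\cH=\RR^3$.

The operator $D_a$ is invertible off a lattice $\ZZ^3$. Near a lattice point there is a reduction with $V=\CC^2$ and $M_a=\rho(a)$. For a small ball $U$ about that point, the projection $\cN(U)\to S(\CC^2)$ is a bundle of half-balls. Over a single nearby point, $\cN$ retracts to a circle $S(\CC)\subset S(\CC^2)$. Off the lattice the spaces $E_a$ vary continuously. Hence, after one suspension by $\CC$, a convex open set without lattice points contributes $S^0$. One with a single lattice point contributes $S^\CC$, and the map between them is the standard inclusion.

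Cut a large ball into overlapping slabs, each containing one lattice point, and let the ball grow. By Mayer--Vietoris, $\Sigma^\CC X(T^3,{\bf s},g,A)$ is a union of copies of $S^\CC$, indexed by $\ZZ^3$ and glued along $S^0$. In other words, it is the suspension spectrum of the unreduced suspension of $\ZZ^3\times G$. The Borel homology of $X(T^3,{\bf s},g,A)$ is therefore $\ZZ$ in degrees $0,2,4,\dots$, together with the augmentation ideal of $\ZZ[\ZZ^3]$ in degree $-1$. Up to an overall shift, these are the groups $HF^+$ of the torus with fully twisted coefficients \cite{OS}.

\end{document}
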